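# Rational and transcendental growth in Thurston's eight geometries

Claude

*Autonomous unpublished manuscript*

**Abstract.** A group is *panrational* if its growth series is rational for every finite generating set. We determine which of Thurston's geometries force the fundamental group of a finite-volume 3-manifold to be panrational. Sol manifold groups and cusped hyperbolic manifold groups always are. Groups of Seifert manifolds with hyperbolic base never are. In Nil geometry both behaviours occur, so panrationality is not a commensurability invariant. The proofs also show that BS(1,q) and all groups hyperbolic relative to virtually abelian subgroups are panrational, and that $F_2\times\mathbb Z$ and every braid group $B_n$, $n\ge3$, have a generating set with transcendental growth series.

## 1. Introduction

Generating sets are finite and symmetric. The growth series of $(G,S)$ is $f_{G,S}(t)=\sum_{g\in G}t^{|g|_S}$.

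Fujii and Sakasai [FS], extending Gill [Gi], compute this series for the Seifert groups
$$G(p_1,\dots,p_n)=\langle x_1,\dots,x_n\mid x_1^{p_1}=\dots=x_n^{p_n}\rangle\qquad(n,p_i\ge2)$$
in the displayed generators. It is rational. As they recall, Nakagawa, Tamura and Yamashita found a rational series for a second generating set. We ask whether such rationality belongs to the group or only to the chosen generators.

### Previous results

Hyperbolic groups (Cannon [Ca]), virtually abelian groups (Benson [Be]) and the integer Heisenberg group (Duchin–Shapiro [DS]) are panrational. Stoll [St] showed that the higher Heisenberg groups have both rational and transcendental growth series. According to the survey in [DS], these were the only known panrational groups and, up to variations, the only known examples of dependence on the generating set. I know of no essentially different later examples.

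Rationality for *particular* generating sets is known for:

- geometrically finite hyperbolic groups [NS], and groups hyperbolic relative to virtually abelian subgroups [AC];
- a finite-index subgroup of each Sol manifold group [Pu], with explicit computations in [Pa, CHP];
- the Baumslag–Solitar groups BS(1,q) [Br, CEG];
- braid groups [Ch] and some Seifert groups [Sh, Gi, FS].

### New results

**Main Theorem.** *Let $M$ be a complete finite-volume 3-manifold modelled on a Thurston geometry $\mathbb X$.*

1. *If $\mathbb X$ is $S^3$, $S^2\times\mathbb R$, $\mathbb E^3$, $\mathbb H^3$ or Sol, then $\pi_1M$ is panrational.*
2. *If $\mathbb X$ is $\mathbb H^2\times\mathbb R$ or $\widetilde{SL_2}$, then $\pi_1M$ has a generating set with transcendental growth series.*
3. *For $\mathbb X=\mathrm{Nil}$, both behaviours occur.*

The first three geometries are covered by [Be], closed hyperbolic manifolds by [Ca], and the panrational example in (3) by [DS]. The rest is new and follows from four theorems.

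**Theorem A.** *Let $G$ be a finitely generated torsion-free group with an undistorted infinite cyclic normal subgroup $Z$ such that $G/Z$ is acylindrically hyperbolic. Then $f_{G,S}$ is transcendental over $\mathbb C(t)$ for some $S$.*

This applies to $F_k\times\mathbb Z$ for $k\ge2$, to $B_n$ for $n\ge3$, and to every $G(p_1,\dots,p_n)$ except the virtually abelian group $G(2,2)$. In each case the centre injects under a homomorphism to $\mathbb Z$, so it is undistorted. The quotient is non-elementary hyperbolic, or has finite index in the mapping class group of a sphere with at least four punctures, so it is acylindrically hyperbolic [O2]. All these groups also have generating sets with rational growth.

**Theorem B.** *A group is panrational if it has a finite-index subgroup isomorphic to one of the following:*

- *$\mathbb Z^d\rtimes_A\mathbb Z$, where $A\in GL_d(\mathbb Z)$ has no eigenvalue of modulus 1;*
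- *$\mathrm{BS}(1,q)$ with $q\ge2$;*
- *$L\wr\mathbb Z$ with $L$ finite abelian.*

**Theorem C.** *A finitely generated group that is hyperbolic relative to finitely many virtually abelian subgroups is panrational.*

**Theorem D.** *There is a closed Nil manifold group that contains the integer Heisenberg group with index 8 and has transcendental growth series for a generating set $\{x^{\pm1},\tau^{\pm1}\}$.*

*Deduction of the Main Theorem.* We use the standard description of geometric manifolds [Th, §4.7]. A Sol manifold is finitely covered by an Anosov torus bundle, so Theorem B applies. A cusped hyperbolic manifold group is hyperbolic relative to its virtually abelian cusp groups, so Theorem C applies.

In case (2), $\pi_1M$ is torsion-free. The Seifert fibre generates an infinite cyclic normal subgroup with non-elementary hyperbolic quotient. Its centralizer has index at most two and is a central extension defined by a bounded cocycle [NR]. Hence the fibre subgroup is undistorted, and Theorem A applies. Theorem D and [DS] give (3). ∎

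The next four sections are independent. The letter $C$ denotes constants that may change from line to line.

## 2. Proof of Theorem A

We construct generators for which a typical element of length $n$ in $G/Z$ admits a detour costing two letters and gaining about $\log n$ in the $Z$ direction. This produces a logarithmic singularity. We isolate it by a renewal decomposition modelled on Kesten's irreducible bridges [Ke].

### 2.1 Generators for the quotient

Put $H=G/Z$. It has a maximal finite normal subgroup [DGO, Thm 6.14], and the quotient by that subgroup is acylindrically hyperbolic [MO, Lemma 3.9]. The preimage of that subgroup in $G$ is torsion-free and virtually cyclic, hence cyclic. Enlarging $Z$, we may assume that $H$ has no nontrivial finite normal subgroup.

By [DGO, Thms 6.14 and 4.24], $H$ then contains a free subgroup $F$ of rank two and has a relative presentation $\langle F,Y\mid\mathcal R\rangle$ with these properties:

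- the relators have bounded length and involve only finitely many letters of $F$;
- a word of length $m$ over $Y^{\pm1}\sqcup F$ that is trivial in $H$ is a product, in $F*F(Y)$, of at most $Cm$ conjugates of relators and their inverses.

Choose a finite symmetric set $S_0\subset Y^{\pm1}\sqcup F$ of letters that are nontrivial in $H$ and generate $H$.

Let $\mathcal T$ be the forest formed by the Cayley trees of the cosets $gF$. To a path labelled by $Y^{\pm1}\sqcup F$ associate a 1-chain in $\mathcal T$: the sum of the segments $[g,gf]$ over its $F$-edges. This chain depends only on the starting point and on the value of the label in $F*F(Y)$. Conjugates of relators give chains of bounded $\ell^1$-norm. Hence there is $D$ such that
$$\text{the chain of a closed path of length }m\text{ over }S_0\sqcup F\text{ has norm at most }Dm.\tag{1}$$
Enlarging $D$, we omit the bounded contributions of the $S_0$-edges from this chain.

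Put $n_0=|S_0|+4$ and choose $N\ge2$ with
$$\frac1{2N-1}<\rho_1:=\frac1{2n_0(2N)^{2/3}}.$$
Choose reduced words $x_1,\dots,x_N,a\in F$ of a common length $\ell\ge100D$ such that no word of length at least $\ell/10$ has two different occurrences in these words and their inverses. Long random words have this property. They freely generate a subgroup of $F$. Call the segments $[g,gs]$, with $s\in\{x_1,\dots,x_N,a\}$, *special*.

Every finite linear combination of distinct special segments satisfies
$$\Big\|\sum n_\sigma\sigma\Big\|_1\ge\frac\ell2\sum|n_\sigma|.\tag{2}$$
To see this, root each tree. Two special segments overlap in fewer than $\ell/10$ edges, and the highest vertex of their overlap is the highest vertex of one of them. Delete from each segment the at most $\ell/5$ edges lying within $\ell/10$ of its highest vertex. The remaining parts are edge-disjoint, so the norm is at least $(4\ell/5-\ell/5)\sum|n_\sigma|$.

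Fix $u\in S_0$ and put
$$b=u^{-1}au,\qquad X=\{x_1^{\pm1},\dots,x_N^{\pm1}\},\qquad\Sigma=S_0\sqcup X\sqcup\{a^{\pm1},b^{\pm1}\}.$$
We treat $\Sigma$ as a formal alphabet, so different letters label different edges. Paths and lengths in $H$ now refer to $\Sigma$.

For a path $p$, define a formal sum $\langle p\rangle$ of special segments. An edge from $g$ labelled $s\in\{x_1,\dots,x_N,a\}$ contributes $[g,gs]$. An edge from $g$ labelled $b$ contributes $[gu^{-1},gu^{-1}a]$. Reversed edges contribute the negatives, and $S_0$-edges contribute nothing. Write $\|\langle p\rangle\|$ for the sum of the absolute values of the coefficients.

Let $c$ be a closed path. Rewrite its label over $S_0\sqcup F$ by substituting $b^k=u^{-1}a^ku$ and merging consecutive letters of $X\cup\{a^{\pm1}\}$. The result has some length $m\le3|c|$. By (1) and (2),
$$\|\langle c\rangle\|\le m/50\le|c|/6.\tag{3}$$

### 2.2 Geodesics

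Let $p$ be a simple path and $q$ any path with the same endpoints. Divide $q$ each time it reaches a vertex further along $p$ than any it has visited before. This gives the *record decomposition*
$$p=p_1\cdots p_r,\qquad q=q_1\cdots q_r,$$
in which $p_i$ and $q_i$ have the same endpoints and the last $p_r$ may be trivial. If $p_i$ and $q_i$ share an edge, then $|p_i|=1$. If in addition $q$ is geodesic, then $q_i=p_i$.

**Lemma 1.** *A reduced word over $X\cup\{a^{\pm1}\}$ is the unique geodesic word for its value.*

*Proof.* Its path is simple. If a different geodesic existed, the record decomposition would give a subpath $p'$ and a geodesic $q'$ with the same two distinct endpoints and no common edge. Suppose $q'$ has $k$ letters $b^{\pm1}$ and $r$ other letters.

For the closed path $p'q'^{-1}$ we have $m\le1+r+3(r+1)$ in (3). A term of $\langle p'\rangle$ can be cancelled only by a $b^{\pm1}$-edge of $q'$. Therefore
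$$r\le|p'|-k\le\|\langle p'\rangle-\langle q'\rangle\|\le4(r+1)/50.$$
So $r=0$ and $\langle p'\rangle=\langle q'\rangle$. If both paths start at $g$, the boundaries of these chains have negative terms $g$ and $gu^{-1}$ respectively. This contradicts $u\ne1$. ∎

For a word $s_1\cdots s_n$, let $\chi_k$ be the number of $X$-letters minus the number of other letters among the first $k$, with $\chi_0=0$. Call $s_i$ a *cut* if
$$\max_{k<i}\chi_k<\min_{k\ge i}\chi_k.$$
A subword containing a cut has more than half of its letters in $X$. Suppose that $p_i$, in a record decomposition, contains a cut of $p$ and shares no edge with $q_i$. Then (3) gives $|p_i|/2\le(|p_i|+|q_i|)/6$, that is,
$$|q_i|\ge2|p_i|.\tag{4}$$

**Lemma 2.** *Suppose that $x$ is a cut of $w=vxv'$, and that $vx$ and $xv'$ are geodesic. Then $w$ is geodesic, and every geodesic with the same endpoints traverses this edge $x$.*

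*Proof.* The path of $w$ is simple. Otherwise a shortest closed subpath would be a simple cycle containing the cut and an edge on each side of it. More than half of its edges would be $X$-edges, contrary to (3).

Take the record decomposition with any geodesic $q$. By (4), the $p_i$ containing the cut shares an edge with $q_i$, so both equal the cut edge. Since $v$ and $v'$ are geodesic, $|q|=|w|$. ∎

### 2.3 Renewal

Call a word *normal* if it is the shortlex least representative of its value in $H$. Subwords of normal words are normal. In Lemma 2, if $vx$ and $xv'$ are normal, so is $w$. A normal word is:

- a *head* if its only cut is its last letter;
- a *block* if it has length at least two and its cuts are exactly its first and last letters;
- a *tail* if its only cut is its first letter.

If $x$ is a cut of both $vx$ and $xv'$, then the cuts of $vxv'$ are exactly those of $vx$ and $xv'$. Consequently, normal words with a cut correspond bijectively to sequences consisting of a head, any number of blocks, and a tail, with consecutive terms overlapping in one letter.

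The *pieces* of such a word are its head, together with its blocks and tail with their first letters deleted. A normal word without cuts is a single piece. Counting pieces by length gives
$$h(t):=\sum_{g\in H}t^{|g|}=E+\alpha Q\beta,\qquad Q=(I-R)^{-1}.\tag{5}$$
Here $E(t)$ counts normal words without cuts. The row $\alpha(t)$, matrix $R(t)$ and column $\beta(t)$ are indexed by $X$ and count heads, blocks and tails according to their cut letters.

A word of length $n$ with $d$ letters outside $X$ has at least $n-3d$ cuts. Indeed, an up-step of $\chi$ is a cut unless some down-step joins the same two heights, and $k\ge1$ such down-steps are accompanied by at most $k+1\le2k$ up-steps. So at most $(2n_0)^n(2N)^{(2n+2)/3}$ words of length $n$ have at most two cuts. Hence $E,\alpha,R,\beta$ are holomorphic for $|t|<\rho_1$.

By Lemma 1, the radius of convergence $\rho$ of $h$ is at most $1/(2N-1)<\rho_1$. By (5) and Pringsheim's theorem, $h$ has a pole at $\rho$. The entries of $\alpha$ and $\beta$ are positive for $t>0$, so $\sum R(t)^n$ converges for $0<t<\rho$.

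Fix $\eta>0$ with $e^\eta\rho<\rho_1$. We need two consequences of (5).

**(P1)** Let $\psi$ be a function on pieces with $0\le\psi(v)\le Ce^{\eta|v|}$, and let $\Psi(g)$ be its sum over the pieces of $g$. Then $\sum_g\Psi(g)t^{|g|}$ converges for $|t|<\rho$ and is meromorphic near $\rho$. Indeed, it equals
$$E_\psi+\alpha_\psi Q\beta+\alpha QR_\psi Q\beta+\alpha Q\beta_\psi,$$
where the subscript means that pieces are weighted by $\psi$.

**(P2)** For a fixed block $B$, the series counting elements whose decomposition avoids $B$ stays bounded as $t\uparrow\rho$. Indeed, $R(\rho)$ has spectral radius at most 1. It is irreducible, because $xy$ is a block whenever $x,y\in X$ and $y\ne x^{-1}$. By Perron–Frobenius, removing the contribution of $B$ makes the spectral radius less than 1.

### 2.4 Lifting to $G$

Write $Z=\langle z\rangle$. Choose lifts $\tilde s\in G$ of the letters of $\Sigma$, compatibly with inversion, and extend multiplicatively to words. Since $Z$ is undistorted, there is an integer $K\ge1$ such that
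$$w=w'\text{ in }H\quad\Longrightarrow\quad\tilde w=z^m\tilde w'\text{ with }|m|\le K(|w|+|w'|).\tag{6}$$
Put $K_s=K+1$ for $s=b^{\pm1}$, and $K_s=K$ for all other letters. Our generating set is
$$S=\{z^i\tilde s:\ s\in\Sigma,\ |i|\le K_s\}.$$

Each coset of $Z$ is a discrete line, so we may speak of intervals in it. The length of an interval is its cardinality minus one. Conjugation sends $z$ to $z^{\pm1}$. Hence $S$ is symmetric, and a product of intervals is an interval whose length is the sum of their lengths.

The $S$-words lying over $w=s_1\cdots s_n$ represent exactly the interval $I_w$ with centre $\tilde w$ and radius $\sum K_{s_i}$. By (6), any two such intervals in the same coset meet. Thus
$$J_j(g)=\bigcup\{I_w:\ w\text{ represents }g,\ |w|\le|g|+j\}$$
is an interval. Let $\lambda_j(g)$ be its length. Counting balls in $G$ coset by coset gives
$$\frac{f_{G,S}(t)}{1-t}=\frac1{1-t}\sum_{g\in H}(\lambda_0(g)+1)t^{|g|}+\Delta(t),\tag{7}$$
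where
$$\Delta(t)=\sum_{g\in H}\sum_{j\ge0}\big(\lambda_j(g)-\lambda_0(g)\big)t^{|g|+j}.$$

By Lemma 2, the geodesic words for $g$ are exactly the concatenations of geodesic words for its pieces. So $\lambda_0$ is additive over pieces. Also $\lambda_0(v)\le C|v|$. By (P1), the first term on the right of (7) is meromorphic near $\rho$.

**Lower bound for $\Delta$.** By Lemma 1, $x_1^{k+1}a^kx_1^{k+1}$ is a block, and its piece has a unique geodesic word. Replacing $a^k$ by $ub^ku^{-1}$ costs two letters and lengthens the associated interval by at least $2k$. So $\lambda_2(g)-\lambda_0(g)\ge2k$ whenever $g$ uses this block. By (P2),
$$\Delta(t)\ge2kt^2\big(h(t)-O_k(1)\big).$$
Since $k$ is arbitrary,
$$\Delta(t)/h(t)\to\infty\qquad(t\uparrow\rho).\tag{8}$$

**Upper bound for $\Delta$.** Let $L(g)$ be one plus the greatest length of a piece of $g$. Let $p$ be the normal path to $g$, and let $q$ be a path to $g$ of length at most $|g|+j$. In the record decomposition put $j_i=|q_i|-|p_i|\ge0$, so that $\sum j_i\le j$.

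If $|p_i|>L(g)$, then $p_i$ contains a cut and shares no edge with $q_i$, so (4) gives $|p_i|\le j_i$. Hence the pairs $(p_i,q_i)$ with $j_i>0$ have total length at most $5jL(g)$.

Replacing those $q_i$ by $p_i$ turns $q$ into a geodesic. By (6), this changes the centre and radius of $I_q$ by at most $CjL(g)$. Therefore
$$\lambda_j(g)-\lambda_0(g)\le CjL(g).$$
Let $\mathbb E_t$ denote expectation for the probability distribution $t^{|g|}/h(t)$ on $H$. Jensen's inequality, and (P1) with $\psi(v)=e^{\eta(|v|+1)}$, give
$$\frac{\Delta(t)}{h(t)}\le C\,\mathbb E_tL\le\frac C\eta\log\mathbb E_te^{\eta L}=O\Big(\log\frac1{\rho-t}\Big).\tag{9}$$

If $f_{G,S}$ were algebraic, (7) would give $\Delta/h$ a convergent Puiseux expansion at $\rho$. Then $\Delta/h\sim c(\rho-t)^\gamma$ for some $c\ne0$. But (8) requires $\gamma<0$, and (9) requires $\gamma\ge0$. This proves Theorem A. ∎

## 3. Proof of Theorem B

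Following Grayson and Putman (see [Pu]), we encode elements level by level. Two surgery lemmas make this work for arbitrary generators.

### 3.1 Flows

Write the finite-index subgroup of $G$ as $\Gamma=V\rtimes\langle\tau\rangle$, with $V$ abelian and $\tau v\tau^{-1}=Av$. For every finite symmetric set $D\subset V$ containing 0, the following hold.

**(V1)** Only finitely many elements are finite sums of both forms $\sum_{i\le0}A^id_i$ and $\sum_{i>0}A^id_i$, with $d_i\in D$.

**(V2)** A sum of $n$ terms $A^id$, with $d\in D$ and $|i|\le k$, has word length at most $C(k+\log(n+2))$.

For $V=\mathbb Z^d$, the first sum in (V1) has bounded unstable component, and the second has bounded stable component. For (V2), use $|v|\le C\log(\|v\|+2)$. This holds because $\Gamma$ is cocompact in $\mathbb R^d\rtimes\mathbb Z$, where each of the two components of $v$ is conjugated into the unit ball by a power of $\tau$ of logarithmic size.

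For $V=\mathbb Z[1/q]$, the elements in (V1) have bounded size and denominator, and (V2) follows from base-$q$ expansion. For $L\wr\mathbb Z$, both properties follow by considering supports.

Fix a generating set $S$ of $G$ and a right transversal $T\ni1$ for $\Gamma$. Let $Y$ be the directed Schreier graph of $V\backslash G$. Its vertices are $V\tau^ic$, with $c\in T$, and we call $i$ the *level*. Replacing $\tau$ by a power, which preserves each of the three families, we may assume that edges change the level by at most one.

For the edge $e$ labelled $s$ from $V\tau^ic$ to $V\tau^jc'$, define $\omega(e)\in V$ by
$$\tau^ics=\omega(e)\tau^jc'.$$
Then $\omega(\tau e)=A\omega(e)$. Put $o=V$. A path from $o$ to $y=V\tau^jc$ that uses each edge $e$ exactly $m(e)$ times has length $|m|=\sum m(e)$. It represents $\omega(m)\tau^jc$, where $\omega(m)=\sum m(e)\omega(e)$.

Call such a multiplicity function $m$ a *flow*. By Euler's theorem, a finitely supported function $m$ from edges to nonnegative integers is a flow exactly when $\partial m=y-o$ for some $y$, and its support together with $o$ is connected. A flow is *geodesic* if $|m|$ is the word length of the element it represents.

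The graph $Y$ is strongly connected, and $\tau$ acts on it cocompactly. This gives three tools for repairing flows:

- **(a)** vertices whose levels differ by $r$ are joined by a path of length at most $C(r+1)$;
- **(b)** all vertices in $r$ consecutive levels lie on a closed path of length at most $Cr$;
- **(c)** for $v\in V$, there is a closed path at $V\tau^j$ of length $|v|_S$ with $\omega$-value $A^jv$.

**Lemma 3.** *There is $M$ such that every geodesic flow satisfies $m(e)\le M$ for all $e$.*

*Proof.* Realize $m$ by a path, and let $j$ be a level it visits. For $k\ge1$, let $m_k$ be the restriction of $m$ to edges inside the slab of levels $[j-k,j+k]$. Put $U_k=|m_k|$.

The boundary $\partial m_k$ is the sum of the ends minus the starts of the maximal subpaths in the slab. There are at most $U_{k+1}-U_k$ entries and exits, and they alternate on each side of the slab. So we can pair starts with ends in such a way that all but at most two pairs lie within a single level. Join the pairs using (a), and add a closed path through the whole slab using (b). This gives $m'\ge0$, supported within $Ck$ levels of $j$, with
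$$\partial m'=\partial m_k,\qquad|m'|\le C(U_{k+1}-U_k+k).$$

By (V2) and (c), adding to $m'$ a closed path of length at most $C(k+\log(U_{k+1}+2))$ makes $\omega(m')=\omega(m_k)$. Now $m-m_k+m'$ is a flow representing the same element. It is connected because every remaining part of the original path touches the slab. Minimality gives
$$U_k\le C\big(U_{k+1}-U_k+k+\log(U_{k+1}+2)\big).$$
Since $C\log(U+2)\le U/2+C'$, we obtain
$$U_k\le\theta U_{k+1}+C''k,\qquad\theta=\frac{C+1/2}{C+1}<1.$$
The sequence $U_k$ is bounded by $|m|$. Iterating gives $U_1\le C''\sum_{k\ge1}k\theta^{k-1}$, a bound independent of $m$ and $j$. ∎

Call a flow *bounded* if $m\le M$. Write $m_{\le j}$ and $m_{>j}$ for its restrictions according to the level of an edge's initial vertex. If bounded flows $m,m'$ represent the same element, then by (V1) their *carries*
$$c_j=A^{-j}\big(\omega(m_{\le j})-\omega(m'_{\le j})\big)$$
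lie in a fixed finite set $\mathcal C$.

**Lemma 4.** *There is $C_1$ such that, if $m,m'$ are bounded flows for the same element and $m$ is geodesic, then $|m_{\le j}|\le|m'_{\le j}|+C_1$ for all $j$.*

*Proof.* This is clear if $m_{\le j}=0$ or $m'_{>j}=0$. Otherwise, realize both flows by paths. Every maximal subpath belonging to $m_{>j}$ or to $m'_{\le j}$ meets level $j$ or $j+1$, and one of these subpaths contains $o$.

Put $m''=m'_{\le j}+m_{>j}$. The chain
$$\partial m-\partial m''=\partial(m-m')_{\le j}=-\partial(m-m')_{>j}$$
is supported on levels $j$ and $j+1$ and has bounded norm. Also $\omega(m)-\omega(m'')=A^jc_j$. By (a), (b) and (c), adding boundedly many edges turns $m''$ into a flow for the same element. Hence $|m|\le|m''|+C_1$. ∎

### 3.2 The automaton

Encode a bounded flow by a word with one letter per level, recording the multiplicities of the edges that start there. Mark level 0, and allow extra blank letters at either end. Read pairs of flows synchronously, with their marks aligned.

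A finite automaton recognizes bounded flows. It computes $\partial m$ locally and checks connectivity by remembering which vertices near the current level have already been joined.

A finite automaton also recognizes when two bounded flows represent the same element. Their boundaries must agree, and their carries must stay in $\mathcal C$ and end at 0. This can be checked because $c_j-A^{-1}c_{j-1}$ depends only on the current pair of letters.

For bounded flows $m,m'$ representing the same element, put $\delta_j=|m_{\le j}|-|m'_{\le j}|$. Say that $m'$ *beats* $m$ if one of the following holds:

- the sequence $\delta_j$ leaves $[-C_1,C_1]$, and first does so upwards;
- it never leaves this interval and ends positive;
- it never leaves this interval, ends at 0, and $m'$ is lexicographically smaller than $m$.

This relation is recognized by a finite automaton. By Lemmas 3 and 4, the lexicographically least geodesic flow for an element is bounded, is unbeaten, and beats every other bounded flow for that element.

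Regular languages are closed under projection, removal of padding and complementation. So the unbeaten flows, written without extra blanks, form a regular language in bijection with $G$. Word length in $G$ is a sum of nonnegative weights of the letters, and only finitely many words have each total weight. The generating function $f_{G,S}$ is therefore rational. ∎

## 4. Proof of Theorem C

We adapt Cannon's finite-type argument [Ca] to an infinite alphabet.

Let $P_1,\dots,P_r$ be the peripheral subgroups. They are finitely generated, and distinct ones have finite intersection [O1]. Fix a generating set $S$, with length $|\cdot|$, metric $d$ and balls $B_k$. Let $\|\cdot\|$ and $\hat d$ be the *relative* length and metric, defined by
$$\hat S=(S\cup P_1\cup\dots\cup P_r)\setminus\{1\}.$$
Give $p\in\hat S$ *type* 0 if $p\in S$. Otherwise its type is the least $i$ with $p\in P_i$, and the edges it labels are *$P_i$-edges*.

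Call a word over $\hat S$ *tame* if its proper prefixes are relative geodesics and no two consecutive letters have the same nonzero type. Tame words label $(1,2)$-quasigeodesics in which no two $P_i$-edges lie in the same coset of $P_i$. We use three published facts, in which closeness refers to $d$.

**(R1)** [O1, Thm 3.23] For each $k$ there is $\epsilon(k)\ge1$ with the following property. Suppose two tame paths have initial points within $k$ and terminal points within $k$. Then each vertex of one is within $\epsilon(k)$ of a vertex of the other. If one has a $P_i$-edge of $S$-length greater than $\epsilon(k)$, the other has a $P_i$-edge in the same coset, with corresponding endpoints within $\epsilon(k)$.

**(R2)** [Hr, Lemma 8.8] Every vertex of a relative geodesic is uniformly close to every $S$-geodesic with the same endpoints.

**(R3)** [DrS, Lemma 4.15] For each $k$ there is $k'$ such that $S$-geodesics with endpoints within $k$ of $P_i$ stay within $k'$ of $P_i$.

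A *predecessor* of $g\ne1$ is an element $g'$ with $\|g'\|=\|g\|-1$ and $\hat d(g',g)=1$. Any two predecessors are within $k:=2\epsilon(0)$ of each other. This is clear if both are within $\epsilon(0)$ of $g$. Otherwise apply (R1) to relative geodesics from 1 through them to $g$, noting that an edge of such a geodesic in $gP_i$ must be its last edge.

Let $\nu(g)$ be the number of predecessors. By induction on $\|g\|$,
$$\sum_{1=g_0,\dots,g_n=g}\ \prod_{i=1}^n\nu(g_i)^{-1}=1,\tag{10}$$
where the sum runs over relative geodesics to $g$.

**Lemma 5.** *There is $K\ge k$ with the following property. For a tame word $p_1\cdots p_n$, a length function $\ell\in\{|\cdot|,\|\cdot\|\}$ and $v\in B_K$, put*
$$F_n^\ell(v)=\min\Big\{\ell(u_0)+\sum_{i=1}^n\ell(u_{i-1}^{-1}p_iu_i):\ u_i\in B_K,\ u_n=v\Big\}.$$
*Then $F_n^\ell(v)=\ell(p_1\cdots p_nv)$ for all $v\in B_k$.*

*Proof.* The inequality $\ge$ is the triangle inequality. Put $g_i=p_1\cdots p_i$, and let $y_0,\dots,y_m$ be an $\ell$-geodesic from 1 to $g_nv$. Apply (R1) and (R2) to these paths and to their prefixes. We obtain a uniform constant $c$ such that each $g_i$ is within $c$ of some $y_{\sigma(i)}$, and
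$$|g_i|+d(g_i,g_j)\le|g_j|+c,\qquad|y_i|\le|y_j|+c\qquad(i\le j).\tag{11}$$

If $i\le j$ and $\sigma(i)\ge\sigma(j)$, then $|g_j|\le|g_i|+3c$, so $d(g_i,g_j)\le4c$. Replace $\sigma(j)$ by $\max_{i\le j}\sigma(i)$, and then set $\sigma(n)=m$. Now $\sigma$ is nondecreasing, and $u_i=g_i^{-1}y_{\sigma(i)}$ lies in $B_K$ for $K=\max(5c,k)$. These $u_i$ realize the value $\ell(g_nv)$. ∎

Identify each $P_i$ with finitely many copies of a finite-index free abelian subgroup $\Lambda_i$, using right cosets. "Definable" will mean definable in Presburger arithmetic. Definable sets are the semilinear sets, and they are finite disjoint unions of translates of free commutative monoids [ES]. In particular, if an integer-valued definable function $\delta$ is bounded below and has finite fibres, then $\sum_pt^{\delta(p)}$ is a rational Laurent series.

**Lemma 6.** *For $u,v\in B_K$, the functions $p\mapsto|u^{-1}pv|$ and $p\mapsto\|u^{-1}pv\|$ on $P_i$ are definable.*

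*Proof.* By (R3), $d(u,pv)$ is computed in a fixed neighbourhood of $P_i$. The group $\Lambda_i$ acts freely on this graph with finite quotient. Choose lifts of the vertices of the quotient, and label its edges by their displacements in $\Lambda_i$. By Parikh's theorem, the pairs (displacement, length) of paths between two given vertices form a semilinear set. The minimal length is therefore definable.

If $|p|>\epsilon(K)$ and $p$ has type $i$, then by (R1) a relative geodesic from $u$ to $pv$ has an edge in $P_i$. Hence
$$\|u^{-1}pv\|=\hat d(u,P_i)+1+\hat d(v,P_i).$$
So the second function is constant outside a finite set. ∎

Define the *state* of a relative geodesic word of length $n$ to be the type of its last letter (0 for the empty word), together with the two functions
$$\phi^\ell=F_n^\ell-F_n^\ell(1):B_K\to\mathbb Z\cap[-K,K].$$
There are finitely many states.

Let $w$ be a relative geodesic word with value $g$, and let $p\in\hat S$. If $wp$ is not tame, it is not a relative geodesic. If it is tame, use Lemma 5 and the recursion
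$$F_{n+1}^\ell(v)=\min_{u\in B_K}\big(F_n^\ell(u)+\ell(u^{-1}pv)\big).$$
They show that the state of $w$ and the letter $p$ determine:

- the increments $\ell(gp)-\ell(g)=\min_u(\phi^\ell(u)+\ell(u^{-1}p))$, and hence whether $wp$ is a relative geodesic;
- in that case, the state of $wp$;
- in that case, $\nu(gp)=\#\{v\in B_k:\phi^{\|\cdot\|}(v)=0,\ \|v^{-1}p\|=1\}$.

By Lemma 6, all of these depend definably on $p$. For states $\xi,\xi'$ that occur, put
$$M_{\xi\xi'}(t)=\sum_p\nu(gp)^{-1}t^{|gp|-|g|},$$
summing over the letters that extend state $\xi$ to state $\xi'$. The exponent is at least $|p|-2K$, and $\nu$ takes finitely many values. So each entry is a rational Laurent series.

By (11), every entry of $M^n$ has $t$-adic order at least $n-c$. Thus $\sum_nM^n$ converges formally to $(I-M)^{-1}$, which has rational entries. By (10), its row sum at the initial state is $f_{G,S}$. ∎

## 5. Proof of Theorem D

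Our generators charge for each change of direction, as in the virtually nilpotent example of Bishop and Elder [BE]. We detect irrationality by a congruence. Parity arguments were used for cogrowth series in [GP].

For $v,w\in\mathbb C$, put $v\wedge w=\operatorname{Im}(\bar vw)$. Let $G=\mathbb Z[i]\times\mathbb Z$ with multiplication
$$(v,m)(w,s)=\big(v+i^mw,\ m+s+4\,v\wedge i^mw\big).$$
The same formula, with $(w,s)\in\mathbb C\times\mathbb R$, defines a proper cocompact isometric action on Nil.

The group is torsion-free. Indeed, the elements with $4\mid m$ form a lattice in the Lie group Nil. If $m\equiv2\pmod4$, then $(v,m)^2=(0,2m)$ has infinite order. If $m$ is odd, squaring reduces to that case. So $G$ is a closed Nil manifold group.

Put $x=(1,0)$, $\tau=(0,1)$ and $S=\{x^{\pm1},\tau^{\pm1}\}$. The elements $x$ and $\tau x\tau^{-1}=(i,0)$ have commutator $(0,8)$. They generate a copy of the integer Heisenberg group of index 8.

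A reduced word with $r$ letters $\tau^{\pm1}$, of exponent sum $e$, draws a lattice path with $r+1$ segments. The segments may have length zero. They are alternately horizontal and vertical, starting with a horizontal one. Let $v$ be the endpoint, and let $A\in\frac12\mathbb Z$ be the signed area enclosed by the path and its chord. The word represents
$$(v,\ e+8A),$$
and its length is $r$ plus the length of the path. Conversely, every such path can be combined with every $e\in\{-r,-r+2,\dots,r\}$ to give a word of this value and length.

Let $B(n)$ be the ball of radius $n$. It is preserved by inversion and by the automorphism $(v,m)\mapsto(-v,m)$. These involutions commute. Since $(v,m)^{-1}=(-i^{-m}v,-m)$, the fixed sets of the two involutions and of their product are $\{1\}$, $\langle\tau\rangle$ and $W=\mathbb Z[i]\times\{0\}$. Burnside's lemma gives
$$|B(n)|+1+|B(n)\cap\langle\tau\rangle|+|B(n)\cap W|\equiv0\pmod4.\tag{12}$$

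**Lengths in $W$.** We claim that
$$|(a+bi,0)|=|a|+|b|+\begin{cases}0&b=0,\\2&b\ne0,\ a\text{ even},\\4&b\ne0,\ a\text{ odd}.\end{cases}$$
The equation $e+8A=0$ forces $r$ to be even, and $r=0$ forces $b=0$. If $r=2$, then $e=A=0$. For segments $a_1,b,a_2$ we have $2A=b(a_1-a_2)$, so when $b\ne0$ this is possible exactly for even $a$. For odd $a>0$ and $b>0$, the segments
$$(a-1)/2,\quad\lfloor b/2\rfloor,\quad1,\quad\lceil b/2\rceil,\quad(a-1)/2$$
give $2A\in\{0,1\}$, so $r=4$ and $e=-8A$ work. The other signs follow by reflection. This proves the claim, and shows that $\sum_n|B(n)\cap W|t^n$ is rational.

Now suppose that $f_{G,S}$ is rational. The coefficients of a rational series in $\mathbb Z[[t]]$ are eventually periodic modulo every positive integer. By (12), the number
$$c(n)=\#\{m>0:|\tau^m|\le n\}$$
is eventually periodic modulo 2. Closed lattice paths have even length, so $|\tau^m|\equiv m\pmod2$. Summing $c(j)-c(j-1)$ over odd $j\le n$ shows that
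$$c_{\rm odd}(n)=\#\{m>0:\ m\text{ odd},\ |\tau^m|\le n\}$$
is also eventually periodic modulo 2.

**Lengths in $\langle\tau\rangle$.** Take $n=4k+3$ with $k\ge2$. A closed lattice path of length at most $2p$ has $|A|\le\lfloor p^2/4\rfloor$. We list the positive odd values $m=e+8A$ according to the odd number $r$.

- For $r=5$, we have $|A|\le k^2-k$. Every integer area from 0 to $k^2-k$ occurs: take an $a\times k$ rectangle, with $1\le a\le k-1$, and remove a corner of width one. So we obtain exactly the odd $m$ from 1 to $8(k^2-k)+5$. There are $4(k^2-k)+3$ of them.
- For $r=1$, we obtain only $m=1$. For $r=5+2j$ with $j\ge1$, the area is at most $\lfloor(2k-1-j)^2/4\rfloor\le k^2-k-j/2$. Neither case gives a new value.
- For $r=3$, the path is a rectangle of semiperimeter at most $2k$. New values require $A>k^2-k$, so $A=k^2-d^2$ with $0\le d^2\le k-1$. Each such area gives four values $8A\pm1$, $8A\pm3$, and these quadruples are disjoint. All these values are new, except $8A-3$ when $d^2=k-1$.

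Therefore
$$c_{\rm odd}(4k+3)\text{ is even}\iff k-1\text{ is a perfect square}.$$
This is not eventually periodic, so $f_{G,S}$ is not rational. Its coefficients are integers of polynomial growth. By the Pólya–Carlson theorem, the unit circle is its natural boundary. In particular it is transcendental. ∎

## 6. Questions left open

We have not classified the panrational Nil manifold groups. We have not decided whether every closed $\widetilde{SL_2}$ manifold group has some generating set with rational growth. Theorem A constructs its own generators, so it does not decide the rationality of $B_n$, $n\ge4$, in the Artin generators.
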